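\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\phi}{\varphi}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\AInn}{\operatorname{AInn}}
\newcommand{\Det}{\operatorname{Det}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\Bott}{\operatorname{Bott}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ka}{\overline{K}{}_1^{\rm alg}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\ep}{\epsilon}
\newcommand{\dt}{\delta}
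\newcommand{\CA}{$C^*$-algebra}

\title{Cocycle conjugacy for automorphisms of $\JS$-stable simple \CA s}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a unital separable simple nuclear $\JS$-stable \CA\ which has a tracial state and satisfies the UCT. Let $\alpha$ and $\beta$ be automorphisms of $A$ which absorb the strongly outer automorphism of the Jiang--Su algebra. We show that, if $\alpha$ and $\beta$ are asymptotically unitarily equivalent, then there are an approximately inner automorphism $\mu$ and a unitary $w\in A$ such that
$$
\mu\circ\alpha\circ\mu^{-1}=\Ad w\circ\beta .
$$
Nothing is assumed about the projections of $A$, its trace simplex, or the action on traces. When the extremal traces form a compact finite dimensional space, this classifies all strongly outer automorphisms of $A$ up to cocycle conjugacy. The proof rests on the bound $2\pi$ for the exponential length of central sequences of unitaries whose Bott maps and determinants vanish. Examples are given in which the cocycle conjugacy classes are exactly the conjugacy classes of homeomorphisms of a prescribed compact space.
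\end{abstract}

\section{Introduction}

Let $A$ be a unital \CA. Two automorphisms $\alpha$ and $\beta$ of $A$ are cocycle conjugate if
\begin{equation}\label{cc}
\mu\circ\alpha\circ\mu^{-1}=\Ad w\circ\beta
\end{equation}
for some automorphism $\mu$ and some unitary $w$. Connes (\cite{Co}) proved that all aperiodic automorphisms of the hyperfinite II$_1$ factor are cocycle conjugate. It is a long-standing problem to find the counterpart of this theorem for the \CA s classified in the Elliott program. There aperiodicity is replaced by strong outerness, and the $K$-theoretic and tracial obstructions are collected in the relation of asymptotic unitary equivalence. The question becomes whether two strongly outer automorphisms satisfy (\ref{cc}) as soon as
$$
\beta(a)=\lim_{t\to\infty}u_t\alpha(a)u_t^*\quad\text{for all } a\in A,
$$
for some continuous path of unitaries $u_t$.

We recall the earlier work. For Kirchberg algebras the answer is yes (Nakamura \cite{Na}; see \cite{GS} for general amenable groups). In the finite case, automorphisms with the Rokhlin property were classified for UHF-algebras, AF-algebras, and simple A$\T$- and AH-algebras of real rank zero (\cite{HO}, \cite{K1}, \cite{EK}, \cite{K2}, \cite{M}). Lin (\cite{Lconj}) treated Rokhlin automorphisms in tracial rank at most one. Sato (\cite{Sa}) showed that the Jiang--Su algebra $\JS$ has a unique strongly outer automorphism $\sigma$ up to cocycle conjugacy. Matui and Sato (\cite{MS}) extended this to a class of algebras of rational tracial rank zero, under a finiteness assumption on the traces. To our knowledge the question has remained open for general classifiable algebras, even for those with the $K$-theory of $\JS$ and infinitely many extremal traces.

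The difficulty is one of exponential length. The intertwining argument of Evans and Kishimoto requires one to write almost central unitaries in the form $v\alpha(v^*)$, up to a small error. This is done by spreading a path of unitaries over a tower, and the path must be short compared with the height of the tower. When projections do not separate traces, the de la Harpe--Skandalis determinant forces arbitrarily long paths.

Lin (\cite[Theorem 4.6]{Lexp}) found that, in $\JS$-stable algebras of rational tracial rank at most one, the determinant is the only cause of long paths: unitaries in the closed commutator subgroup have exponential length at most $2\pi$. He compared the given unitary with a model exponential by means of a uniqueness theorem. He also showed that the determinant can be adjusted without disturbing the other invariants, if one accepts logarithms of large norm (\cite[Theorem 3.10]{Lexp}). We carry out both steps in the central sequence algebra, where a unitary has one determinant for each projection over $A$. Under the appropriate vanishing conditions we obtain
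$$
u=\exp(iwhw^*)\exp(-ih),\qquad \|h\|\le\pi,
$$
with $w$ and $h$ central (Theorem \ref{length}). We then show that any asymptotic unitary equivalence can be adjusted so that its increments satisfy these conditions (Theorem \ref{adjust}).

Let $A$ be unital, separable, simple, nuclear and $\JS$-stable, with a tracial state and the UCT. We prove that asymptotically unitarily equivalent automorphisms of $A$ which absorb $\sigma$ are cocycle conjugate. In fact the cocycle conjugacy classes of such automorphisms correspond bijectively to the conjugacy classes in
$$
\Aut(A)/\AInn(A),
$$
where $\AInn(A)$ is the group of asymptotically inner automorphisms (Theorem \ref{main}). Absorption of $\sigma$ plays the part that $\JS$-stability plays for algebras. It holds for every automorphism of the form $\alpha\otimes\sigma$, and it follows from finite Rokhlin dimension with commuting towers (\cite{Sz}). By a theorem of Wouters (\cite{Wo}), it follows from strong outerness when the extremal traces form a compact finite dimensional space. In that case we obtain a classification of all strongly outer automorphisms (Corollary \ref{outer}).

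For other simplices absorption remains a hypothesis here. We do not prove that it follows from strong outerness; see \cite{OAI} for the related absorption of the trivial action. Nor do we compute $\Aut(A)/\AInn(A)$ in general (see \cite{KK} and \cite{Linv} for some classes). When $K_1(A)=0$ and $K_0(A)$ is free, we show that the action on the Elliott invariant is a complete invariant (Theorem \ref{free}).

The uniqueness theorem we use is that of \cite{CGSTW}. The passage from two coprime towers to $\JS$ follows Winter's deformation technique (\cite{Wi}), which was applied to group actions in \cite{MS}. The final intertwining is that of \cite{EK}.

\section{Notations}

\begin{df}\label{Dclass}
For a unital \CA\ $B$, we write $U(B)$ for its unitary group and $T(B)$ for its tracial state space. Traces are extended to $M_k(B)$ as $\tau\otimes{\rm Tr}$, and $\rho: K_0(B)\to\Aff(T(B))$ is the pairing.

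Let $\CC$ be the class of unital separable simple nuclear $\JS$-stable \CA s which satisfy the UCT and have a tracial state. It is closed under tensoring with $M_k$ and with $\JS$. Its members have stable rank one (\cite{Ro}), hence cancellation of projections.

Let $A\in\CC$. Put $A_\infty=\ell^\infty(A)/c_0(A)$, and let $A_\omega$ be the norm ultrapower along a fixed free ultrafilter. Put $F_\infty=A_\infty\cap A'$ and $F_\omega=A_\omega\cap A'$. There is a canonical map $F_\infty\to F_\omega$. An automorphism of $A$ acts on all these algebras, and we keep the same letter for it.

By \cite[Theorem 2.2]{DW}, there is an isomorphism $\iota:A\otimes\JS\to A$ such that $a\mapsto\iota(a\otimes1)$ is asymptotically unitarily equivalent to $\id_A$. In particular:
\begin{itemize}
\item[(Z)] for any finite subset $\mathcal F\subset A$ and $\ep>0$, there is an isomorphism $\iota:A\otimes\JS\to A$ with $\|\iota(a\otimes1)-a\|<\ep$ for all $a\in\mathcal F$.
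\end{itemize}
It follows that every separable subset of $A_\infty$ commutes with a unital copy of $\JS$ in $A_\infty$.

We fix a self-adjoint $h_0\in\JS$ whose distribution under the trace $\tau_\JS$ is normalized Lebesgue measure on $[-\pi,\pi]$ (\cite[Theorem 2.1]{Ro}), and put $z=\exp(ih_0)$. Then $\tau_\JS(h_0)=0$ and $\tau_\JS(z^n)=0$ for $n\ne0$.
\end{df}

\begin{df}\label{Ddet}
For a piecewise smooth path $y$ in $U(M_k(B))$, its determinant (\cite{HS}) is
$$
\Det(y)(\tau)=\frac1{2\pi i}\int\tau(y'(t)y(t)^*)\,dt,\qquad\tau\in T(B).
$$
It depends only on the homotopy class with fixed endpoints, so it is defined for continuous paths. It is additive under concatenation and under pointwise products. If two paths start at the same point and stay within $\dt<1$ of each other, their determinants differ by at most $k\dt$. The determinant of a loop is the image under $\rho$ of its class in $K_0(B)$.

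Let $\Ka(B)$ be the quotient of $\bigcup_kU(M_k(B))$ by the closure of its commutator subgroup. We write this group additively and denote the class of $u$ by $\bar u$. There is a natural exact sequence (\cite{Th})
$$
\Aff(T(B))\xrightarrow{\ \Th\ }\Ka(B)\xrightarrow{\ \Pi\ }K_1(B)\to0,\qquad \ker\Th=\overline{\rho(K_0(B))},
$$
and $\Th(\Det(y))=\overline{y(1)}-\overline{y(0)}$ for every path $y$ on $[0,1]$.
\end{df}

\begin{df}
The total invariant $\Inv(B)$ of \cite{CGSTW} consists of the total $K$-theory $\underline K(B)$ with the class of the unit, the order unit space $\Aff(T(B))$, and the group $\Ka(B)$. A morphism is a triple of morphisms between these objects which intertwines $\rho$, $\Th$, $\Pi$ and certain natural maps $\zeta^{(n)}:K_0(B;\Z/n)\to\Ka(B)$. The only fact we need about $\zeta^{(n)}$ is that $\Pi\circ\zeta^{(n)}$ is the Bockstein map, whose values are torsion elements.
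\end{df}

We will use the following (\cite[Theorems B and 1.1]{CGSTW}).

\begin{thm}\label{class}
Let $C$ be a unital separable nuclear \CA\ satisfying the UCT, and let $A\in\CC$.

{\rm(1)} Suppose that a morphism $\Inv(C)\to\Inv(A)$ takes each tracial state of $A$ to a faithful trace on $C$. Then it is induced by a unital embedding, which is unique up to approximate unitary equivalence.

{\rm(2)} Two full unital homomorphisms $C\to A_\infty$ which induce the same morphism $\Inv(C)\to\Inv(A_\infty)$ are unitarily equivalent.
\end{thm}

\begin{df}\label{Dsigma}
An automorphism $\theta$ of $A$ is {\it asymptotically inner} if $\theta=\lim_{t\to\infty}\Ad u_t$ pointwise, for a continuous path of unitaries $u_t$. These automorphisms form a normal subgroup $\AInn(A)$. An automorphism $\alpha$ is {\it strongly outer} if, for each $n\ne0$ and each $\alpha^n$-invariant $\tau\in T(A)$, the extension of $\alpha^n$ to $\pi_\tau(A)''$ is outer.

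Let $\{s_j\}$ be a dense sequence in $U(\JS)$ in which every term is repeated infinitely often, and put
$$
\sigma=\bigotimes_{j=1}^\infty\Ad s_j\quad\text{on }\JS^{\otimes\infty}\cong\JS .
$$
We say that $\alpha$ {\it absorbs} $\sigma$ if it is cocycle conjugate to $\alpha\otimes\sigma$. Since $\sigma\otimes\sigma$ is conjugate to $\sigma$, every automorphism of the form $\alpha\otimes\sigma$ absorbs $\sigma$. If $\alpha$ absorbs $\sigma$, then the following holds.
\begin{itemize}
\item[(E)] For every $s\in U(\JS)$ and every separable subset $D\subset F_\omega$, there is a unital homomorphism $\pi:\JS\to F_\omega\cap D'$ with $\alpha\circ\pi=\pi\circ\Ad s$.
\end{itemize}
Indeed, inner automorphisms act trivially on $F_\omega$, so we may replace $\alpha$ by $\alpha\otimes\sigma$. Let $\pi$ be given by the embeddings of the tensor factors number $j(1),j(2),\dots$, where $s_{j(i)}\to s$ and $j(i)$ grows fast enough for $\pi(\JS)$ to commute with $D$.

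Property (E) implies strong outerness. Suppose that $\alpha^n$ is inner on $\pi_\tau(A)''$. By Kaplansky's density theorem, $\alpha^n(x)-x$ then has $2$-norm zero for all $x\in F_\omega$. This contradicts (E) for $s=z$, because $z^n$ is not central in $\JS$ and $\tau_\JS$ is faithful. In particular $\sigma$ is strongly outer, so it represents the unique class found in \cite{Sa}.
\end{df}

\section{Exponential length of central sequences}

In this section $A\in\CC$ and $C=A\otimes C(\T)$.

\begin{df}\label{DN}
Let $\uu\in C(\T)$ be the identity function. For a projection $p\in M_k(A)$, put $\uu_p=p\otimes\uu+(1-p)\otimes1$. The group $K_1(C)\cong K_1(A)\oplus K_0(A)$ is generated by the classes of unitaries over $A\otimes1$ and of the $\uu_p$. Hence $\Ka(C)$ is generated by the classes of these unitaries together with the range of $\Th$.

For $u\in U(F_\infty)$, define $\phi_u:C\to A_\infty$ by $\phi_u(a\otimes f)=af(u)$. Put
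$$
u_p=\phi_u(\uu_p)=pu+1-p\quad\text{and}\quad\Bott(u)=\underline K(\phi_u)-\underline K(\phi_1).
$$
The usual path from ${\rm diag}(u,v)$ to ${\rm diag}(uv,1)$ in $M_2(F_\infty)$ shows that $\Bott(uv)=\Bott(u)+\Bott(v)$. Also $(uv)_p=u_pv_p$.

Let $N_0(A)$ be the group of those $u\in U(F_\infty)$ for which $\Bott(u)$ vanishes on $K_0(C)$ and on $K_i(C;\Z/n)$ for $i=0,1$ and all $n\ge2$. Let
$$
N(A)=\{u\in N_0(A):\ \overline{u_p}=0\text{ in }\Ka(A_\infty)\text{ for all projections }p\text{ over }A\}.
$$
This is a group, and $\Bott(u)=0$ on all of $\underline K(C)$ when $u\in N(A)$. If $\gamma$ is an automorphism of $A_\infty$ with $\gamma(A)=A$, then $\phi_{\gamma(u)}=\gamma\circ\phi_u\circ(\gamma^{-1}|_A\otimes\id)$. Therefore $\gamma(N(A))=N(A)$.

Note that $K_i(C;\Z/n)$ is annihilated by $n^2$. So $\Bott(u)$ vanishes on all these groups whenever the image of $u$ in the abelianization of $U(F_\infty)$ is divisible by every positive integer.
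\end{df}

The following is the analogue of \cite[Theorem 4.6]{Lexp} for central sequences.

\begin{thm}\label{length}
Let $u\in N(A)$. Then there are $w\in U(F_\infty)$ and a self-adjoint $h\in F_\infty$ with $\|h\|\le\pi$ such that
$$
u=\exp(iwhw^*)\exp(-ih).
$$
In particular, $u$ is joined to $1$ in $U(F_\infty)$ by a $2\pi$-Lipschitz path on $[0,1]$ with zero determinant.
\end{thm}

\begin{proof}
Choose a unital copy of $\JS$ in $A_\infty$ which commutes with $A$ and $u$, and regard $h_0$ and $z$ as elements of it. We compare $\phi_{uz}$ with $\phi_z$.

Both maps are full. Indeed, a nonzero ideal of $C$ contains $1\otimes f$ for some $f\neq0$. The function $\lambda\mapsto f(\lambda z)$ in $C(\T,\JS)$ is nowhere zero, hence full, and it is mapped to $f(uz)$ and to $f(z)$ by unital homomorphisms.

Let $\tau\in T(A_\infty)$. Since $\JS$ has a unique trace,
$$
\tau(a(uz)^n)=\tau(au^n)\tau_\JS(z^n)=0=\tau(az^n)\quad\text{for all }a\in A\text{ and }n\ne0 .
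$$
So the two maps agree on traces. They agree on $\underline K(C)$ because $\Bott(u)=0$. They agree on $A$, and $\overline{(uz)_p}=\overline{z_p}$ for all $p$, so they agree on $\Ka(C)$.

By \ref{class}(2) there is a unitary $w\in A_\infty$ with $\Ad w\circ\phi_z=\phi_{uz}$. It commutes with $A$, and $wzw^*=uz$. Take $h=h_0$. The required path is $t\mapsto\exp(itwhw^*)\exp(-ith)$.
\end{proof}

The next three lemmas allow us to recognize elements of $N(A)$ from representing sequences. Some care is needed, since a sequence of null-homotopic unitaries may well be nontrivial in $K_1(A_\infty)$.

\begin{lem}\label{seqdet}
Let $y_j\in U(M_k(A))$ satisfy $\overline{y_j}=\Th(f_j)$, where $\|f_j\|\to0$. Then $(y_j)$ has class zero in $\Ka(A_\infty)$.
\end{lem}

\begin{proof}
By \cite{CP}, there are self-adjoint $h_j\in A$ with $\tau(h_j)=f_j(\tau)$ for all $\tau\in T(A)$ and $\|h_j\|\to0$. After multiplying $y_j$ by ${\rm diag}(\exp(-2\pi ih_j),1,\dots,1)$, we may assume that $\overline{y_j}=0$.

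Put $B=M_k(A)$. The unitaries $y_j\otimes z$ and $1\otimes z$ define embeddings of $C(\T)$ into $B\otimes\JS$. Both induce Haar measure for every trace, and they agree on $\Ka$. Since $K_*(C(\T))$ is free, they also agree on total $K$-theory. By \ref{class}(1), $y_j\otimes1$ is a limit of commutators $w(1\otimes z)w^*(1\otimes z)^*$. By (Z), $y_j$ is within $1/j$ of a single commutator in $U(B)$. Hence $(y_j)$ is a commutator in $U(M_k(A_\infty))$.
\end{proof}

No bound on the lengths of the paths is assumed in the next lemma.

\begin{lem}\label{paths}
Let $y_j:[0,1]\to U(A)$ be continuous paths with $y_j(0)=1$, such that $\sup_t\|[y_j(t),a]\|\to0$ for all $a\in A$. Then $u=(y_j(1))_j$ belongs to $N_0(A)$.
\end{lem}

\begin{proof}
The paths define a homomorphism from $C$ to $C([0,1],A)_\infty$. Let $e$ be a projection over $C$, and lift its image to a sequence of paths of projections $e_j(t)$. The sequences $(e_j(0))$ and $(e_j(1))$ represent $\phi_1(e)$ and $\phi_u(e)$, and they are termwise equivalent. So $\Bott(u)$ vanishes on $K_0(C)$.

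Fix $m\ge1$. It remains to show that $u$ is divisible by $m$ in the abelianization of $U(F_\infty)$. Divide $[-\pi,\pi]$ into $m$ equal intervals. Let $b_i\in\JS$ be obtained by applying to $h_0$ the tent function of height one on the $i$-th interval. The $b_i$ are mutually orthogonal and have the same distribution, with support $[0,1]$. Both $b=\sum_ib_i$ and $1-b$ have Lebesgue distribution. Apply \ref{class}(1) to embeddings of $C([0,1])$ into $\JS$. It shows that each $b_i$ is approximately unitarily equivalent to $b_1$, and that $1-b$ is approximately unitarily equivalent to $b$.

For a unitary $y\in A\otimes C([0,1])$ and a positive contraction $c\in\JS$, let $y[c]\in A\otimes\JS$ be the image of $y$ under $a\otimes f\mapsto a\otimes f(c)$. It depends continuously on $c$, and
$$
\|[y[c],a\otimes1]\|\le\sup_t\|[y(t),a]\|.
$$
Put $\tilde y_j(t)=y_j(1-t)^*y_j(1)$. This is again an asymptotically central sequence of paths starting at $1$. By functional calculus,
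$$
y_j(1)\otimes1=y_j[b]\,\tilde y_j[1-b],\qquad y_j[b]=\prod_{i=1}^my_j[b_i],\qquad \tilde y_j[b]=\prod_{i=1}^m\tilde y_j[b_i].
$$
Hence $y_j(1)\otimes1$ is within $1/j$ of a product of $m$ conjugates of $y_j[b_1]$ and $m$ conjugates of $\tilde y_j[b_1]$, with all conjugating unitaries in $1\otimes\JS$.

By (Z), choose isomorphisms $\iota_j:A\otimes\JS\to A$ such that $\iota_j(a\otimes1)\to a$ for all $a\in A$ and $\|\iota_j(y_j(1)\otimes1)-y_j(1)\|\to0$. They carry all the unitaries just mentioned to central sequences. Thus, in $U(F_\infty)$, $u$ is a product of $m$ conjugates of one element and $m$ conjugates of another.
\end{proof}

\begin{lem}\label{exist}
Let $D_n:K_0(A)\to\Aff(T(A))$, $n\ge1$, be arbitrary group homomorphisms. There are unital homomorphisms $\psi_n:C\to A$ with the following properties, where $c_n=\psi_n(1\otimes\uu)$.

{\rm(1)} $\psi_n(a\otimes1)\to a$ for all $a\in A$.

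{\rm(2)} $\overline{\psi_n(\uu_p)}=\Th(D_n([p]))$ for all $n$ and all projections $p$ over $A$.

{\rm(3)} $(c_{n(j)})_j\in N_0(A)$ whenever $n(j)\to\infty$.
\end{lem}

\begin{proof}
Let $\iota$ be as in \ref{Dclass}, and put $\chi(a\otimes f)=\iota(a\otimes f(z))$. Then $\chi$ is an embedding, and $\chi(\uu_p)=\iota(\exp(ip\otimes h_0))$ has class zero in $\Ka(A)$. Since $z$ is homotopic to $1$, we have $K_0(\chi)=K_0(\phi_1)$, where $\phi_1$ is viewed as a map into $A$.

Let ${\rm pr}:K_1(C)\to K_0(A)$ vanish on $K_1(A)$ and send $[\uu_p]$ to $[p]$. Add
$$
\Th\circ\frac{D_n}{n!}\circ{\rm pr}\circ\Pi
$$
to the $\Ka$-component of $\Inv(\chi)$. The added term takes values in $\ker\Pi$ and vanishes on the range of $\Th$. It also vanishes on the range of each $\zeta^{(l)}$, because $D_n$ kills torsion. So the result is again a morphism. By \ref{class}(1) it is induced by an embedding $\chi_n$.

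The restriction of $\chi_n$ to $A$ has the same invariant as $\id_A$. After conjugating by unitaries, we may therefore assume that $\chi_n(a\otimes1)\to a$ for all $a$. Define
$$
\psi_n(a\otimes f)=\chi_n(a\otimes f(\uu^{n!})).
$$
Then (1) and (2) hold, and $K_0(\psi_n)=K_0(\phi_1)$.

Let $c=(c_{n(j)})_j$. By (1), any sequence of unitaries taken from $\chi_{n(j)}(1\otimes C(\T))$ is central. Hence $c$ has an $m$-th root in $U(F_\infty)$ for every $m$. If $e$ is a projection over $C$, then $\phi_c(e)$ is represented by $(\psi_{n(j)}(e))_j$. By cancellation, each of these projections is equivalent to $\phi_1(e)$. This proves (3).
\end{proof}

\begin{df}
Let $\theta\in\Aut(A)$. A sequence of unitaries $X_n\in A$ is a {\it tame sequence} for $\theta$ if $\Ad X_n\to\theta$ pointwise and
$$
(X_{m(j)}^*X_{n(j)})_j\in N(A)\quad\text{whenever }m(j),n(j)\to\infty .
$$
In that case $(X_{m(j)}X_{n(j)}^*)_j\in N(A)$ as well. Indeed, it is the conjugate of $(X_{n(j)}^*X_{m(j)})_j$ by the unitary $(X_{m(j)})_j$, which normalizes $A$.
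\end{df}

\begin{thm}\label{adjust}
Every asymptotically inner automorphism of $A$ has a tame sequence.
\end{thm}

\begin{proof}
Let $\theta=\lim_t\Ad u_t$, and let $p$ be a projection over $A$. Call a continuous path $x_t$, $t\ge t_0$, {\it admissible} for $p$ if
$$
x_t^*x_t=p,\qquad x_tx_t^*=\theta(p),\qquad\|x_t-u_tp\|\to0 .
$$
The polar part of $\theta(p)u_tp$ is admissible for large $t_0$. For $n\ge t_0$, let $d_p(n)$ be the determinant of the path $x_{t_0}^*x_t+1-p$, $t_0\le t\le n$. Put $d_p(n)=0$ for $n<t_0$. For $m,n\ge t_0$ we have
\begin{equation}\label{incr}
d_p(n)-d_p(m)=\Det\big(t\mapsto x_m^*x_t+1-p,\ t\text{ from }m\text{ to }n\big).
\end{equation}

Let $V$ be the vector space of all sequences in $\Aff(T(A))$, and let $V_0$ be the subspace of convergent sequences. For two admissible choices, the paths in (\ref{incr}) become uniformly close as $m,n\to\infty$. So the class of $d_p$ in $V/V_0$ depends only on $p$. It is additive under direct sums.

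It is also invariant under equivalence of projections. If $v^*v=p$ and $vv^*=q$, then $\theta(v)x_tv^*$ is admissible for $q$ and gives the same determinants. We obtain a homomorphism $K_0(A)\to V/V_0$. Compose it with a linear section $V/V_0\to V$. This gives homomorphisms $D_n:K_0(A)\to\Aff(T(A))$ such that
\begin{equation}\label{conv}
d_p(n)-D_n([p])\quad\text{converges as }n\to\infty,\text{ for each }p .
\end{equation}

Apply \ref{exist} to the maps $-D_n$, and put $X_n=u_nc_n$. Since $(c_n)$ is a central sequence, $\Ad X_n\to\theta$. Let $m=m(j)$ and $n=n(j)$ tend to infinity, and put
$$
g=(X_m^*X_n)_j=(c_m)_j^*\,(u_m^*u_n)_j\,(c_n)_j .
$$
The outer factors lie in $N_0(A)$ by \ref{exist}. The middle factor lies in $N_0(A)$ by \ref{paths}, applied to the paths $t\mapsto u_m^*u_t$. Moreover, $g_p$ is represented by the unitaries
$$
\psi_m(\uu_p)^*\,(x_m^*x_n+1-p)\,\psi_n(\uu_p).
$$
By (\ref{incr}), their classes in $\Ka(A)$ are
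$$
\Th\big(D_m([p])+d_p(n)-d_p(m)-D_n([p])\big).
$$
The argument of $\Th$ tends to zero by (\ref{conv}). Hence $\overline{g_p}=0$ by \ref{seqdet}, and $g\in N(A)$.
\end{proof}

\section{Stability}

If towers of projections were available, Theorem \ref{length} would be enough to show that elements of $N(A)$ are approximate coboundaries. Without them we must pass between towers of two coprime heights. This requires short paths in a prescribed homotopy class.

We use two known results. First, for $A\in\CC$, the algebra $F_\omega$ has strict comparison with respect to its tracial states (\cite[Lemma 4.7 and Theorem I]{CETWW}, which extends \cite[Theorem 4.1]{BBSTWW}). In particular, if $e$ and $f$ are projections over $F_\omega$ with $\tau(f)<\tau(e)$ for all $\tau\in T(F_\omega)$, then $f$ is equivalent to a subprojection of $e$. Second, for every unital \CA\ $B$, the natural map $\pi_1(U(B\otimes\JS))\to K_0(B\otimes\JS)$ is an isomorphism (\cite{Ji}; see also \cite{Hu}).

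\begin{lem}\label{short}
There is a constant $L$ with the following property. Let $A\in\CC$, and let $y:[0,1]\to U(F_\omega)$ be a path from $1$ to the image of an element of $N(A)$. Suppose that $\Det(y)=0$ in $\Aff(T(F_\omega))$. Then $y\otimes1$ is homotopic in $U(F_\omega\otimes\JS)$, with fixed endpoints, to an $L$-Lipschitz path.
\end{lem}

\begin{proof}
Let $G$ be the universal unital \CA\ generated by the entries of a projection $r_0\in M_2(G)$. Choose a Lipschitz loop $\ell_0$ in $U(G\otimes\JS)$, based at $1$, whose class is $[r_0\otimes1]-[1]$. Let $L_0$ be its Lipschitz constant, and put $L=L_0+2\pi$.

By \ref{length}, there is a $2\pi$-Lipschitz path $y_1$ in $U(F_\omega)$ with zero determinant and the same endpoints as $y$. The loop $\ell=yy_1^*$ has zero determinant. So its class in $K_0(F_\omega)$ is $[e]-[f]$, where $\tau(e)=\tau(f)$ for all $\tau\in T(F_\omega)$.

By comparison, $e\oplus1$ is equivalent to $f\oplus r$ for some projection $r$. Then $\tau(r)=1$ for all $\tau$, so by comparison again we may take $r\in M_2(F_\omega)$. The class of $\ell$ is $[r]-[1]$. Let $\ell_1$ be the image of $\ell_0$ under the homomorphism $G\otimes\JS\to F_\omega\otimes\JS$ determined by $r_0\mapsto r$. The loops $\ell\otimes1$ and $\ell_1$ have the same class in $K_0$, so they are homotopic. Hence $y\otimes1$ is homotopic to $\ell_1\,(y_1\otimes1)$, which is $L$-Lipschitz.
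\end{proof}

\begin{lem}\label{towers}
Let $D$ be a unital \CA, $\alpha\in\Aut(D)$ and $g\in U(D)$. Define an isometry $S$ of $U(D)$ by $S(x)=g\alpha(x)$. Let $\xi:[0,\infty)\to U(D)$ be a continuous path with
$$
\xi(0)=1\quad\text{and}\quad\xi(t+1)=S^{-1}(\xi(t)).
$$
Suppose that there is $L$ such that, for every $n\ge1$, the path $\xi|_{[0,n]}$ is homotopic with fixed endpoints to an $(L/n)$-Lipschitz path on $[0,n]$. Then, for any $\ep>0$, there are $s\in U(\JS)$ and $v\in U(D\otimes\JS)$ such that
$$
\|g\otimes1-v\,(\alpha\otimes\Ad s)(v^*)\|<\ep .
$$
\end{lem}

\begin{proof}
Put $\dt=\ep/2$. Choose coprime integers $p,q\ge2$ with $L/p\le\dt$ and $L/q\le\dt$. For $n=p$ and $n=q$, let $\xi_n$ be the path given by the hypothesis, extended to $[0,\infty)$ by $\xi_n(t+n)=S^{-n}(\xi_n(t))$. Both paths are $\dt$-Lipschitz.

Put $M=pq$. On $[0,M]$, both $\xi_p$ and $\xi_q$ are homotopic to $\xi$ with fixed endpoints. Let $H_r$, $r\in[0,1]$, be such a homotopy from $\xi_p|_{[0,M]}$ to $\xi_q|_{[0,M]}$. Approximate it by a Lipschitz map into $D$ with the same boundary values and take unitary parts. In this way we may assume that all the paths $H_r$ are $L'$-Lipschitz, for some $L'$. Put $H_r=H_0$ for $r<0$ and $H_r=H_1$ for $r>1$.

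We have no control over $L'$. To compensate, we repeat the interval $[0,M]$ many times and perform the homotopy on one copy at a time. Choose $k$ such that $m=M^{k-1}>3L'/\dt$. Put $P=p^k$, $Q=q^k$ and $N=PQ=mM$. Let $\lambda:\R\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ outside $(-1,2)$. For $r\in[-1,m+1]$ and $0\le i<m$, put
$$
a_i(r)=\dt+L'\lambda(r-i),\qquad a(r)=\frac1m\sum_{i=0}^{m-1}a_i(r)\le\dt+\frac{3L'}m<\ep .
$$
The path $S^{-iM}\circ H_{r-i}$ runs from $S^{-iM}(1)$ to $S^{-(i+1)M}(1)$ and is $a_i(r)$-Lipschitz. Concatenate these $m$ paths, rescaling the $i$-th one linearly so that it takes time $Ma_i(r)/a(r)$. We obtain an $a(r)$-Lipschitz path $\eta_r:[0,N]\to U(D)$ from $1$ to $S^{-N}(1)$. It depends continuously on $r$, and
$$
\eta_{-1}=\xi_p|_{[0,N]},\qquad\eta_{m+1}=\xi_q|_{[0,N]} .
$$

Put $v_j(r)=S^j(\eta_r(j))$ for $0\le j\le N$. Then $v_0(r)=v_N(r)=1$, so we may regard $j$ as an element of $\Z/N$. Since $S$ is an isometry,
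\begin{equation}\label{orbit}
\|v_{j+1}(r)-g\alpha(v_j(r))\|=\|\eta_r(j+1)-\eta_r(j)\|\le a(r)<\ep .
\end{equation}
The sequence $v_j(-1)$ has period $p$, and the sequence $v_j(m+1)$ has period $q$.

Let $\Sigma_P\in M_P$ and $\Sigma_Q\in M_Q$ be the cyclic shifts. Since $P$ and $Q$ are coprime, the minimal diagonal projections of $M_P\otimes M_Q$ can be labelled $e_j=e_{j\bmod P}\otimes e_{j\bmod Q}$, $j\in\Z/N$. Then $\Ad(\Sigma_P\otimes\Sigma_Q)(e_j)=e_{j+1}$. Put
$$
v(r)=\sum_{j\in\Z/N}v_j(r)\otimes e_j,\qquad s(r)=\Sigma_P\otimes\Sigma_Q\qquad(-1\le r\le m+1).
$$
By periodicity, $v(-1)\in D\otimes M_P\otimes1$ and $v(m+1)\in D\otimes1\otimes M_Q$.

Extend $v$ to $[-2,m+2]$ by keeping it constant on the two new intervals. On $[-2,-1]$, let $s(r)=\Sigma_P\otimes w(r)$, where $w$ is a path of unitaries from $1$ to $\Sigma_Q$. On $[m+1,m+2]$, let $s(r)=w'(r)\otimes\Sigma_Q$, where $w'$ runs from $\Sigma_P$ to $1$. These changes of $s$ do not affect its action on $v$. By (\ref{orbit}),
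$$
\|v(r)-(g\otimes1)(\alpha\otimes\Ad s(r))(v(r))\|<\ep\quad\text{for all }r\in[-2,m+2].
$$
Now $s$ is a unitary in the dimension drop algebra
$$
Z_{P,Q}=\{f\in C([-2,m+2],M_P\otimes M_Q): f(-2)\in M_P\otimes1,\ f(m+2)\in1\otimes M_Q\},
$$
and $v$ is a unitary in $D\otimes Z_{P,Q}$. Since $Z_{P,Q}$ embeds unitally into $\JS$ (\cite{JS}, \cite{RW}), the lemma follows.
\end{proof}

\begin{thm}\label{stab}
Let $A\in\CC$, and let $\alpha\in\Aut(A)$ absorb $\sigma$. Let $g\in F_\omega$ be the image of an element of $N(A)$. Then, for any $\ep>0$, there is $v\in U(F_\omega)$ such that
$$
\|g-v\alpha(v^*)\|<\ep .
$$
\end{thm}

\begin{proof}
Let $S(x)=g\alpha(x)$ on $U(F_\omega)$. We have
$$
S^{-n}(x)=S^{-n}(1)\alpha^{-n}(x),\qquad S^{-n}(1)=\alpha^{-1}(g^*)\alpha^{-2}(g^*)\cdots\alpha^{-n}(g^*).
$$
Since $N(A)$ is an $\alpha$-invariant group, each $S^{-n}(1)$ is the image of an element of $N(A)$.

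By \ref{length}, there is a path $\xi:[0,1]\to U(F_\omega)$ from $1$ to $S^{-1}(1)$ with zero determinant. Extend it by $\xi(t+1)=S^{-1}(\xi(t))$. The composition of a trace with a power of $\alpha$ is again a trace, so each $\xi|_{[0,n]}$ has zero determinant. By \ref{short}, the hypothesis of \ref{towers} holds for $D=F_\omega\otimes\JS$, the automorphism $\alpha\otimes\id$, the unitary $g\otimes1$ and the path $\xi\otimes1$.

We obtain $s\in U(\JS)$ and a unitary $v_1\in F_\omega\otimes\JS\otimes\JS$ such that
$$
\|g\otimes1\otimes1-v_1\,(\alpha\otimes\Ad(1\otimes s))(v_1^*)\|<\ep .
$$
Choose a separable unital $\alpha$-invariant subalgebra $D_0\subset F_\omega$ with $g\in D_0$ and $v_1\in D_0\otimes\JS\otimes\JS$. Apply (E) to the unitary $1\otimes s$ of $\JS\otimes\JS\cong\JS$. It gives an equivariant unital homomorphism $D_0\otimes\JS\otimes\JS\to F_\omega$ which is the identity on $D_0$. Let $v$ be the image of $v_1$.
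\end{proof}

\section{Cocycle conjugacy}

The following is the argument of \cite{EK}, arranged for tame sequences.

\begin{lem}\label{EK}
Let $A\in\CC$, and let $\alpha,\beta\in\Aut(A)$ absorb $\sigma$. Suppose that $\beta\circ\alpha^{-1}$ has a tame sequence $\{X_n\}$. Then {\rm(\ref{cc})} holds for some approximately inner $\mu$ and some $w\in U(A)$.
\end{lem}

\begin{proof}
Let $\gamma$ be an inner perturbation of $\alpha$ or $\beta$. Let $Y\in U(A)$, let $\mathcal F\subset A$ be finite, and let $\ep>0$. We claim that there is an integer $n(\gamma,Y,\mathcal F,\ep)$ with the following property. If $m$ and $n$ are at least this integer, and $g$ is either $YX_m^*X_nY^*$ or $YX_mX_n^*Y^*$, then there is $v\in U(A)$ with
\begin{equation}\label{claim}
\|g-v\gamma(v^*)\|<\ep\quad\text{and}\quad\|[v,a]\|<\ep\text{ for all }a\in\mathcal F .
\end{equation}
Otherwise there is a sequence of counterexamples, all of the same form, with $m,n\to\infty$. It defines an element of $N(A)$. Apply \ref{stab} to this element and to $\gamma$, and lift the resulting unitary to a sequence of unitaries. This gives a contradiction.

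Let $\{a_i\}$ be dense in $A$. We will choose integers $n_1,n_2,\dots$. Put $Y_0=1$, $\gamma_0=\beta$, and
$$
\begin{array}{lll}
Y_k=Y_{k-1}X_{n_k},&\gamma_k=\Ad Y_k\circ\alpha&\text{for odd }k,\\[2pt]
Y_k=Y_{k-1}X_{n_k}^*,&\gamma_k=\Ad Y_k\circ\beta&\text{for even }k .
\end{array}
$$
For fixed $n_1,\dots,n_{k-1}$, we have $\gamma_k\to\gamma_{k-1}$ pointwise as $n_k\to\infty$. We will also construct unitaries $V_k$ and $W_k$, starting from $V_0=V_1=W_0=W_1=1$. For $k\ge2$, put
$$
\mathcal F_k=\{W_{k-2}\}\cup\{a_i,\ V_{k-2}a_iV_{k-2}^*: i\le k\},\qquad N_k=n(\gamma_{k-2},Y_{k-2},\mathcal F_k,2^{-k}),
$$
and put $N_1=1$. Note that $N_{k+1}$ is known once step $k-1$ is complete.

At step $k$, choose $n_k\ge\max\{N_k,N_{k+1}\}$ so large that
\begin{equation}\label{close}
\|\gamma_k(a_i)-\gamma_{k-1}(a_i)\|<2^{-k}\quad\text{for all }i\le k .
\end{equation}
Suppose that $k\ge2$. Then $\gamma_k=\Ad g_k\circ\gamma_{k-2}$, where
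$$
g_k=Y_kY_{k-2}^*=Y_{k-2}X_{n_{k-1}}^{\mp1}X_{n_k}^{\pm1}Y_{k-2}^* .
$$
Since $n_{k-1},n_k\ge N_k$, the claim (\ref{claim}) gives unitaries $v_k$ and $r_k$ with
$$
g_k=r_kv_k\gamma_{k-2}(v_k^*),\qquad\|r_k-1\|<2^{-k},\qquad\|[v_k,a]\|<2^{-k}\text{ for all }a\in\mathcal F_k .
$$
Put $V_k=v_kV_{k-2}$ and $W_k=r_kv_kW_{k-2}v_k^*$. This completes step $k$.

Let $e\in\{0,1\}$. By induction, for $k\equiv e \pmod 2$,
$$
\gamma_k=\Ad W_k\circ\Ad V_k\circ\gamma_e\circ\Ad V_k^* .
$$
By the choice of $\mathcal F_k$, the sequences $W_k$, $V_ka_iV_k^*$ and $V_k^*a_iV_k$ are Cauchy along $k\equiv e$. So $W_k$ converges to a unitary $w_e$, and $\Ad V_k$ converges to an approximately inner automorphism $\mu_e$, with $\Ad V_k^*\to\mu_e^{-1}$. By (\ref{close}),
$$
\Ad w_0\circ\mu_0\circ\beta\circ\mu_0^{-1}=\Ad w_1\circ\mu_1\circ\Ad X_{n_1}\circ\alpha\circ\mu_1^{-1}.
$$
Take $\mu=\mu_0^{-1}\circ\mu_1$.
\end{proof}

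\begin{thm}\label{main}
Let $A$ be a unital separable simple nuclear $\JS$-stable \CA\ which satisfies the UCT and has a tracial state.

{\rm(1)} If $\alpha,\beta\in\Aut(A)$ absorb $\sigma$ and are asymptotically unitarily equivalent, then there are an approximately inner automorphism $\mu$ and a unitary $w\in A$ such that
$$
\mu\circ\alpha\circ\mu^{-1}=\Ad w\circ\beta .
$$

{\rm(2)} The quotient map induces a bijection from the cocycle conjugacy classes of automorphisms absorbing $\sigma$ onto the conjugacy classes of $\Aut(A)/\AInn(A)$.
\end{thm}

\begin{proof}
Part (1) follows from \ref{adjust} and \ref{EK}.

The map in (2) is well defined, since inner automorphisms are asymptotically inner. It is injective by (1), since conjugates of an automorphism absorbing $\sigma$ also absorb $\sigma$.

To see that it is onto, let $\alpha\in\Aut(A)$. Let $\iota$ be as in \ref{Dclass}, and put $\kappa(a)=\iota(a\otimes1)$. The automorphism $\alpha'=\iota\circ(\alpha\otimes\sigma)\circ\iota^{-1}$ absorbs $\sigma$, and $\alpha'\circ\kappa=\kappa\circ\alpha$. Since $\kappa$ is asymptotically unitarily equivalent to $\id_A$, the automorphisms $\alpha'$ and $\alpha$ are asymptotically unitarily equivalent.
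\end{proof}

\begin{cor}\label{outer}
Let $A\in\CC$, and suppose that the extreme boundary of $T(A)$ is compact and of finite covering dimension. Then two strongly outer automorphisms of $A$ are cocycle conjugate if and only if their images in $\Aut(A)/\AInn(A)$ are conjugate. Every conjugacy class arises from a strongly outer automorphism.
\end{cor}

\begin{proof}
Under this assumption on $T(A)$, Wouters (\cite{Wo}) proved that a strongly outer automorphism of $A$ absorbs every automorphism of $\JS$, in particular $\sigma$. The converse implication was noted in \ref{Dsigma}. Now apply \ref{main}.
\end{proof}

\section{Examples}

Let ${\rm Ell}(A)=(K_0(A),[1_A],K_1(A),T(A),\rho)$. For $A\in\CC$, every automorphism of ${\rm Ell}(A)$ is induced by an automorphism of $A$ (\cite{CGSTW}).

\begin{thm}\label{free}
Let $A\in\CC$, with $K_1(A)=0$ and $K_0(A)$ a free abelian group. Then the cocycle conjugacy classes of automorphisms absorbing $\sigma$ correspond bijectively to the conjugacy classes of $\Aut({\rm Ell}(A))$.
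\end{thm}

\begin{proof}
Every conjugacy class arises, by the lifting result just quoted and \ref{main}(2). By the same lifting result and \ref{EK}, it remains to find a tame sequence for an automorphism $\theta$ which acts trivially on ${\rm Ell}(A)$.

The map $\Th$ is onto and $K_*(A)$ is torsion free, so $\theta$ acts trivially on $\Inv(A)$. By \ref{class}(1), $\theta=\lim_n\Ad u_n$ for some unitaries $u_n$.

Fix a basis of $K_0(A)$, and let $[p]-[q]$ be one of its elements. For $n\ge n_0$, say, let $x_n$ and $x_n'$ be the polar parts of $\theta(p)u_np$ and $\theta(q)u_nq$. Choose $D_n([p]-[q])\in\Aff(T(A))$ such that
$$
\Th(D_n([p]-[q]))=\overline{x_{n_0}^*x_n+1-p}\;-\;\overline{x_{n_0}'^{\,*}x_n'+1-q},
$$
and let it be $0$ for $n<n_0$. This defines homomorphisms $D_n$. Apply \ref{exist} to the maps $-D_n$, and put $X_n=u_nc_n$.

Let $g=(X_{m(j)}^*X_{n(j)})_j$, where $m(j),n(j)\to\infty$. The assignment $[p]\mapsto\overline{g_p}$ is a homomorphism from $K_0(A)$ to $\Ka(A_\infty)$. For a basis element $[p]-[q]$, the computation in the proof of \ref{adjust} shows that $g_p\oplus g_q^*$ is represented by unitaries which eventually have class zero in $\Ka(A)$. By \ref{seqdet}, the homomorphism vanishes.

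Hence $\Bott(g)=0$ on $K_1(A\otimes C(\T))$. It also vanishes on $K_0(A\otimes C(\T))=K_0(A)$. These groups are torsion free, so they generate the groups with coefficients. Thus $g\in N(A)$.
\end{proof}

Let $X$ be a nonempty compact metrizable space. By \cite{JS}, there is $A_X\in\CC$ with $K_0(A_X)=\Z[1]$ and $K_1(A_X)=0$, whose tracial states are the probability measures on $X$. When $X$ is a point, $A_X=\JS$ and the following is Sato's theorem.

\begin{cor}
Suppose that $X$ has finite covering dimension. Then two strongly outer automorphisms of $A_X$ are cocycle conjugate if and only if they induce conjugate homeomorphisms of $X$. Every homeomorphism of $X$ is induced by a strongly outer automorphism.
\end{cor}

\begin{proof}
The automorphisms of ${\rm Ell}(A_X)$ are the homeomorphisms of $X$. Apply \ref{free} and the proof of \ref{outer}.
\end{proof}

\begin{exm}
The determinant condition in the definition of $N(A)$ cannot be dropped. Let $A=A_X$, and let $f\in C(X,\R)=\Aff(T(A))$ satisfy $\max f-\min f=1$. Apply \ref{exist} with $D_n([1])=nf$. We obtain $(c_n)\in N_0(A)$ with $\overline{c_n}=\Th(nf)$.

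Every path from $1$ to $c_n$ has its determinant in $nf+\Z$, so its length is at least $\pi n$. Thus \ref{length} fails for $(c_n)$.

Now let $\alpha$ act trivially on $X$. Since $\Th$ is onto, $v\alpha(v^*)$ has class zero in $\Ka(A)$ for every unitary $v$. If $\|c_n-v\alpha(v^*)\|<1$, then $nf$ lies within $1/4$ of a constant, which is impossible. Thus \ref{stab} fails for $(c_n)$ as well.
\end{exm}

\end{document}
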